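# The Han–Kobayashi region is not the capacity region of the Gaussian interference channel

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove two negative results for the scalar two-user Gaussian interference channel. First, Gaussian inputs do not exhaust the Han–Kobayashi region, even with arbitrary time sharing and power control. Second, the Han–Kobayashi region with arbitrary input distributions can be strictly smaller than the capacity region. Both failures already occur for the sum rate. Moreover, for every pair of weak cross gains and every $n$, there are powers at which the $n$-letter Han–Kobayashi region is strictly smaller than the capacity region.

## 1. Introduction

Consider the channel

$$Y_1=X_1+aX_2+Z_1,\qquad Y_2=bX_1+X_2+Z_2,\qquad 0<a,b<1,$$

with standard Gaussian noises and average power constraints $P_1,P_2$. Logarithms are natural.

A *mode* of length $n$ consists of two independent pairs $(U_1,X_1)$ and $(U_2,X_2)$, where $X_i\in\mathbb R^n$ has finite second moment and $U_i$ is arbitrary. **All information quantities and mean-square errors attached to a mode are divided by $n$.** For $\{i,j\}=\{1,2\}$ put

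$$\alpha_i=I(X_i;Y_i|U_1,U_2),\quad \beta_i=I(X_i;Y_i|U_j),\quad \gamma_i=I(X_i,U_j;Y_i|U_i),\quad \delta_i=I(X_i,U_j;Y_i),$$

$$B_1=\delta_1+\alpha_2,\quad B_2=\delta_2+\alpha_1,\quad B_3=\gamma_1+\gamma_2,\quad B_4=\delta_2+\alpha_2+\gamma_1,\quad B_5=\delta_1+\alpha_1+\gamma_2 .$$

A *scheme* is a time sharing of finitely many modes with $\langle \mathbb E|X_i|^2/n\rangle\le P_i$, where $\langle\cdot\rangle$ is the time average. The Han–Kobayashi (HK) theorem [1], in the form given in [2], says that nonnegative rates are achievable if

$$R_i\le\langle\beta_i\rangle,\quad R_1+R_2\le\min_{l\le3}\langle B_l\rangle,\quad R_1+2R_2\le\langle B_4\rangle,\quad 2R_1+R_2\le\langle B_5\rangle. \tag{1}$$

Let $\mathrm{HK}_n$ be the closure of the union of these regions over schemes of length $n$. Let $\mathcal G$ be the corresponding region for *Gaussian modes*, in which $n=1$ and each $(U_i,X_i)$ is jointly Gaussian. With $\mathcal C$ the capacity region,

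$$\mathcal G\subseteq \mathrm{HK}_1\subseteq\mathrm{HK}_n\subseteq\mathcal C .$$

### Previous results

The region $\mathcal G$ is optimal under strong interference [1, 3] and is always within one bit of $\mathcal C$ [4]. It attains the corner points [5]. It also attains the sum capacity under low interference [6, 7, 8], a result extended to multiple antennas by Annapureddy and Veeravalli [9] and by Shang and Poor [10]. Nair and Ng [11] showed that multi-letter Gaussian inputs do not enlarge $\mathcal G$.

In the other direction, Nair, Xia and Yazdanpanah [12] showed that HK is suboptimal for certain discrete channels. Abbe and Zheng [13] and Liu [14] found non-Gaussian inputs that beat Gaussian inputs of *constant power*. Those examples were not shown to beat $\mathcal G$, and Liu proved that his instability disappears once power control is allowed.

To my knowledge, neither $\mathcal G\ne\mathrm{HK}_1$ nor $\mathrm{HK}_1\ne\mathcal C$ was known for any two-user Gaussian interference channel. The preprint [15] asserts that $\mathcal G=\mathcal C$ under weak interference. The theorems below contradict that assertion.

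### New results

Write $\Sigma(\mathcal R)$ for the largest sum rate in a region $\mathcal R$.

**Theorem 1 (sum capacity).** Let $a=b$.

(i) If $0.3\le a<1$ and $(P_1,P_2)=(t^4,t^3)$, then

$$\liminf_{t\to\infty}P_1\big[\Sigma(\mathrm{HK}_1)-\Sigma(\mathcal G)\big]\ge\frac{(1-a^2)(1-a^4)}{8a^6}>0 .$$

(ii) There is $a_0<1$ with the following property. For each $a\in(a_0,1)$ there is an integer $k$ such that $\Sigma(\mathrm{HK}_1)<\Sigma(\mathcal C)$ at $(P_1,P_2)=(t^{k+1},t^k)$ for all large $t$.

**Theorem 2 (all weak gains, any number of letters).** Let $a,b\in(0,1)$.

(i) $\mathcal G\ne\mathrm{HK}_1$ at $(P_1,P_2)=(t^4,t^3)$ for all large $t$.

(ii) For every $n$ there is an integer $k$ such that $\mathrm{HK}_n\ne\mathcal C$ at $(P_1,P_2)=(t^{k+1},t^k)$ for all large $t$.

A block of $n$ uses is itself an $n\times n$ MIMO interference channel. So Theorem 2(ii) also gives counterexamples for every number of antennas and, with $n=2$, for the complex scalar channel.

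The gaps we obtain are small, and we do not compute $a_0$, $k$ or the threshold on $t$. The Z-channel and the case of equal powers are not covered.

### The idea

When $P_2\ll P_1$, a near-optimal scheme must keep both outputs almost Gaussian. This forces the first $k-1$ moments of $X_2$ to be nearly Gaussian in almost every mode, which disables power control. The law of $X_2$ is otherwise free.

What remains is to maximize $I(W;W+V)$ per unit of Fisher information $J(V)$. Here $W$ is the rescaled $X_2$, and $V$ is the rescaled private part of $X_1$. This functional also arises in [14]. The ratio $2I/J$ is at most $1$ for Gaussian $W$. We show that it is at most $1+o(1/k)$ in any fixed dimension, but exceeds $1+1/(10k)$ in high dimension.

## 2. Standard tools

Throughout, $G$ and $Z$ denote independent standard Gaussian vectors, $\varphi$ is their density, and $J$ is the trace of the Fisher information matrix. We use the following facts.

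* **De Bruijn.** $\frac{d}{ds}h(V+\sqrt sZ)=\frac12J(V+\sqrt sZ)$, and convolution does not increase $J$. In particular $I(G;G+V)\le J(V)/2$.
* **Stam.** On $\mathbb R$, $h(V)\ge\frac12\log(2\pi e/J(V))$.
* **I-MMSE [16].** $\frac d{ds}I(X;\sqrt sX+Z)$ is half the minimum mean-square error.
* **Talagrand [17].** $W_2^2(\nu,N(0,\sigma^2I))\le2\sigma^2D(\nu\|N(0,\sigma^2I))$.
* **HWI [18].** $h(\nu')-h(\nu)\le\sqrt{J(\nu)}\,W_2(\nu,\nu')$.

Transport inequalities were first applied to interference channels in [5].

Let $H^2(f,g)=\int(\sqrt f-\sqrt g)^2$ and $p_y=p(\cdot-y)$. For a probability measure $\nu$ and a constant $\Lambda\ge1$,

$$H^2(p_y,p*\nu)\le\frac{J(p)}4\int|y-z|^2\,d\nu(z),\qquad f\le\Lambda g\ \Longrightarrow\ D(f\|g)\le C(1+\log\Lambda)H^2(f,g). \tag{2}$$

The first bound follows from $\|\nabla\sqrt p\|_2^2=J(p)/4$ and convexity. The second follows from $x\log x-x+1\le C(1+\log\Lambda)(\sqrt x-1)^2$ on $[0,\Lambda]$.

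We write $\pi_1$ for the density proportional to $\exp(-\sqrt{1+|x|^2})$.

## 3. Information per unit of Fisher information

Quantities in this section are not normalized by the dimension.

A *$k$-pair* consists of independent vectors $W,V\in\mathbb R^N$ such that:

* $W$ is finitely supported and has the same mixed moments of order at most $k$ as $G$;
* $V$ is centered and subgaussian, with $J(V)<\infty$.

Its *rate* and *efficiency* are

$$\iota=\frac1N\inf_{s\ge1}I(W;sW+V),\qquad \eta=\frac{2N\iota}{J(V)} .$$

**Lemma 1.** (i) There are $3$-pairs in dimension one with arbitrarily large efficiency. (ii) For every $k$ there is a $k$-pair, in some dimension, with $\eta\ge1+\frac1{10k}$.

*Proof.* (i) Let $W=\pm A$ with probability $1/(2A^2)$ each, and $W=0$ otherwise. Give $V$ the density $(2/A)\cos^2(\pi v/A)$ on $[-A/2,A/2]$, so that $J(V)=4\pi^2/A^2$. For $s\ge1$, the sum $sW+V$ determines $W$. Hence $\iota\ge2A^{-2}\log A$ and $\eta\ge\pi^{-2}\log A$.

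(ii) Fix $k$, put $M=N^{5k}$, and let $N\to\infty$.

*The vector $W$.* Draw independent standard Gaussian points $w_1,\dots,w_M\in\mathbb R^N$. With high probability, $|w_i|^2=(1+o(1))N$ and $|w_i\cdot w_j|=o(N)$, uniformly in $i\ne j$.

Let $\mathbf e(x)$ be the vector of orthonormal Hermite polynomials of degree at most $k$, starting with the constant $1$. It has $O(N^k)$ entries, and $|\mathbf e(w_i)|=O(N^k)$. The matrix $\mathbf A=M^{-1}\sum_i\mathbf e(w_i)\mathbf e(w_i)^{\mathsf T}$ satisfies $\mathbb E\|\mathbf A-I\|_{\rm HS}^2=O(N^{-3k})$. We can therefore fix points that also satisfy $\|\mathbf A-I\|\le N^{-5k/4}$.

Let $\mathbf u=(1,0,\dots,0)^{\mathsf T}=\mathbb E\,\mathbf e(G)$ and set

$$p_i=M^{-1}\mathbf e(w_i)^{\mathsf T}\mathbf A^{-1}\mathbf u .$$

Then $\sum_ip_i\mathbf e(w_i)=\mathbf u$ and $Mp_i=1+O(N^{-k/4})$. Let $W=w_i$ with probability $p_i$. This vector has the required moments, and its entropy is $\log M-o(1)$.

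*The vector $V$.* Put $\theta_i=w_i/|w_i|$, $q^2=(10k-1)\log N$, and $u(x)=\frac12N^{1/4}(|x|-q)_+^2$. Let $V_0$ have density proportional to

$$\exp\Big(-\tfrac12|v|^2-\sum_iu(v\cdot\theta_i)\Big).$$

This law is symmetric and $1$-strongly log-concave, so $\Pr(|V_0\cdot\theta_i|>x)\le2e^{-x^2/2}$. Fisher information is the mean Laplacian of the potential. Since $Me^{-q^2/2}=\sqrt N$, we get

$$J(V_0)\le N+2N^{3/4}.$$

By Prékopa's theorem, $V_0\cdot\theta_i$ has density $e^{-u}f$ with $f$ even and log-concave. Thus $f\le1/(2q)$ outside $[-q,q]$, and $\Pr(|V_0\cdot\theta_i|>q+1)\le e^{-N^{1/4}/2}$. So $\max_i|V_0\cdot\theta_i|\le q+1$ with probability $1-o(1)$.

Fix $\zeta>0$, and put $\rho=(1+\zeta)q/\sqrt N$ and $V=V_0/\rho$. Suppose $W=w_i$. With probability $1-o(1)$, the inner product of $s\rho W+V_0$ with $\theta_i$ is at least $s(1+\zeta-o(1))q-\sqrt q$, while its inner product with every other $\theta_j$ is at most $s\cdot o(q)+q+1$.

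So $W$ can be decoded, uniformly in $s\ge1$. Fano's inequality gives $2N\iota\ge(10k-o(1))\log N$. On the other hand,

$$J(V)\le(1+\zeta)^2(10k-1+o(1))\log N.$$

Taking $\zeta$ small and $N$ large finishes the proof. ∎

In a fixed dimension such a gain is impossible.

**Lemma 2.** Fix $n$. For every sufficiently large $j$ there is $\omega>0$ with the following property. If the mixed moments of $W\in\mathbb R^n$ of order at most $j$ are within $\omega$ of those of $G$, then every independent $V$ of finite variance satisfies

$$I(W;W+V)\le\big(1+C_nj^{-3/2}\log j\big)\frac{J(V)}2 .$$

*Proof.* Constants $C$ depend only on $n$. Let $p$ be the density of $V$, and assume $J=J(V)<\infty$. Put

$$\nu=(1-j^{-2})\varphi+j^{-2}\pi_1,\qquad q=p*\nu,\qquad\Phi(y)=D(p_y\|q).$$

Then $I(W;W+V)\le\mathbb E\Phi(W)$. By convexity, (2), and $\varphi\le C\pi_1$,

$$\mathbb E\Phi(G)=I(G;G+V)+D(p*\varphi\|q)\le J/2+Cj^{-2}J. \tag{3}$$

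*Step 1: $\Phi$ is smooth.* For unit vectors $\theta$ we have $|\partial_\theta\nu|\le L\nu$ and $|\partial_\theta^2\nu|\le L^2\nu$, with $L=C\sqrt{\log j}$. To see this, use $\nu\ge\varphi/2$ when $|x|\le C\sqrt{\log j}$, and $(1+|x|^2)\varphi\le j^{-2}\pi_1$ elsewhere. Hence $f=\partial_\theta^2\log q$ satisfies $|f|\le2L^2$.

Also $|\partial_\theta^2q|\le L\,|\partial_\theta p|*\nu$. By Cauchy–Schwarz, both $\int(\partial^2_\theta q)^2/q$ and $\int(\partial_\theta q)^4/q^3$ are at most $L^2J$. Therefore $\|f\sqrt q\|_2\le2L\sqrt J$.

We have $\partial_\theta^2\Phi(y)=-\int p_yf$. Differentiating once more and using (2),

$$|\partial_\theta^3\Phi(y)|\le\sqrt J\,\|f\sqrt{p_y}\|_2\le\sqrt J\big(2L\sqrt J+2L^2H(p_y,q)\big)\le\Theta\,(1+|y|),$$

where $\Theta=CJ\log j$.

*Step 2: a polynomial majorant.* Fix a real Schwartz function $\chi$ whose Fourier transform equals $1$ near the origin and is supported in the unit ball. Differentiating the Fourier transform $n+2$ times shows that

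$$\int(1+|z|)\,|\partial_\theta^l\chi(z)|\,dz\le C(1+l)^{n+2}\quad\text{for all } l\ge 0.$$

Take $l$ even with $j-3\le l\le j-2$. Let $\Omega=\sqrt l/10$, and let $\tilde\Phi$ be the convolution of $\Phi$ with $\Omega^n\chi(\Omega\,\cdot)$. The nonconstant moments of $\chi$ vanish, so Step 1 gives

$$|\Phi-\tilde\Phi|(y)\le C\Theta\,\Omega^{-3}(1+|y|),\qquad|\partial_\theta^l\tilde\Phi(y)|\le C\Theta\, l^{n+2}\Omega^{l-3}(1+|y|).$$

Thus $\Phi$ differs from the degree $l-1$ Taylor polynomial of $\tilde\Phi$ at the origin by at most the polynomial

$$\mathcal E(y)=C\Theta\,\Omega^{-3}(2+|y|^2)\Big(1+l^{n+2}\frac{\Omega^l|y|^l}{l!}\Big).$$

Since $\mathbb E|G|^{l+2}\le(2l)^{l/2+1}$, $l!\ge(l/e)^l$ and $e\sqrt2<10$, we have $\mathbb E\,\mathcal E(G)\le C\Theta j^{-3/2}$.

Let $\Pi$ be the Taylor polynomial plus $\mathcal E$. It has degree at most $j$ and satisfies $0\le\Phi\le\Pi\le\Phi+2\mathcal E$. By (3),

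$$\mathbb E\Pi(G)\le(1+Cj^{-3/2}\log j)J/2.$$

By equivalence of norms, the coefficients of $\Pi$ are bounded by $C_{n,j}\mathbb E|\Pi(G)|=C_{n,j}\mathbb E\Pi(G)$. For small enough $\omega$ it follows that $\mathbb E\Phi(W)\le\mathbb E\Pi(W)\le(1+j^{-2})\mathbb E\Pi(G)$. ∎

## 4. Estimates for arbitrary modes

We may assume that all inputs are centered. Put $S_1=bX_1+Z_2$ and $S_2=aX_2+Z_1$, and define

$$M_i=I(X_1,X_2;Y_i),\qquad d_i=\alpha_i-I(X_i;S_i|U_i),\qquad K=I(X_2;Y_1|U_1),$$

$$\psi=\log(1/b)-d_1,\qquad\psi'=\log(1/a)-d_2,\qquad J_i=J(S_i|U_i).$$

Let $\mu_i(s)\le1/s$ be the minimum mean-square error of $X_i$ given $U_i$ and $\sqrt sX_i+Z$. Finally, put

$$\psi_0=h(X_1+Z/b\,|U_1)-h(X_1+Z|U_1),\qquad\Gamma=I(X_1;X_2|Y_1,U_1,U_2).$$

Independence of the users gives

$$\Gamma=I(X_1;X_1+Z|U_1)-\alpha_1=I(X_2;S_2|U_2)-I(X_2;Y_1|U_1,U_2). \tag{4}$$

By (4) and data processing, $\Gamma$ does not increase when either $U_i$ is enlarged by further side information about $X_i$. The I-MMSE and de Bruijn identities give

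$$d_1=\frac12\int_{b^2}^1\mu_1(s)\,ds-\Gamma,\qquad\psi=\psi_0+\Gamma,\qquad\psi_0\ge\frac{1-b^2}2J_1>0. \tag{5}$$

The symmetric statements hold for user 2.

The chain rule gives

$$B_1=M_1+d_2,\qquad B_2=M_2+d_1,\qquad B_4=B_2+K+d_2+\Gamma, \tag{6}$$

and two expressions for $B_3$:

$$\begin{aligned}B_3&=I(X_1;S_1)+\log(1/b)-\psi_0+K+I(X_2;Y_2|U_2)-I(X_2;S_2|U_2)\\&=B_2+I(U_2;Y_1|U_1)-I(U_2;Y_2).\end{aligned}$$

Consequently,

$$B_3\le I(X_1;S_1)+\log(1/b)+K+d_2,\qquad B_3\le B_2+I(U_2;S_2). \tag{7}$$

**Lemma 3.** Every mode of length $n$ satisfies

$$\mu_2(a^2)\le C\big(\psi+J_1\sqrt{\psi+J_1}\big),\qquad d_2\le C'\psi^{3/2}.$$

Here $C$ depends only on $n$ and a positive lower bound for $a$, and $C'$ depends only on $n,a,b$.

*Proof.* Let $p$ be the density of $S_1$ given a value of $U_1$. It is a Gaussian convolution, and $\varphi\le C\varphi*\pi_1$. Hence $p_y\le Ce^{|y|}p*\pi_1$. For $0<z\le1$, (2) gives

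$$D\big(p_y\,\|\,(1-z)p+z\,p*\pi_1\big)\le CJ(p)\,(|y|^2+z)\big(1+|y|+\log(1/z)\big).$$

Let $s\ge a^2/4$ and $0<c\le1$. Put $O=\sqrt sX_2+Z$ and $\Lambda(s)=I(X_2;O|U_2)$. Apply the last bound with

$$y=c\,(X_2-\mathbb E[X_2|U_2,O]),\qquad z=\min(1,\mu_2(s)).$$

(If $\mu_2(s)=0$, the conclusion (8) below is trivial.) This $y$ is independent of $U_1$, has second moment at most $n\mu_2(s)$, and has bounded fourth moment. Averaging and using Cauchy–Schwarz gives

$$I(X_2;cX_2+S_1|U_1,U_2,O)\le CJ_1\sqrt{\mu_2(s)}.$$

Therefore

$$I(X_2;cX_2+S_1|U_1,U_2)\le\Lambda(s)+CJ_1\sqrt{\mu_2(s)}. \tag{8}$$

With $c=1$ and $s=a^2$, this says $d_2\le CJ_1\sqrt{\mu_2(a^2)}$.

Adding noise increases entropy, so

$$I(X_2;Y_1|U_1,U_2)\le\psi_0+I(X_2;abX_2+S_1|U_1,U_2).$$

Combining this with (4) and (8) gives

$$\frac12\int_s^{a^2}\mu_2=\Lambda(a^2)-\Lambda(s)\le\psi+CJ_1\sqrt{\mu_2(s)} .$$

The function $\mu_2$ is nonincreasing. Taking $s=a^2/4$ gives $\mu_2(a^2/2)\le C(\psi+J_1)$. Taking $s=a^2/2$ then gives the first claim. The second follows from $d_2\le CJ_1\sqrt{\psi+J_1}$ and (5). ∎

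**Lemma 4.** Let $a=b$, $n=1$ and $\ell=\log(1/a)$, and put

$$\lambda=\ell-d_1-d_2=\psi-d_2=\psi'-d_1 .$$

There is $c>0$, depending only on $a$, such that $\lambda\ge c\min(\psi,\psi')$ in each of these cases:

(i) the mode is Gaussian and $0.3\le a<1$;

(ii) the mode is arbitrary and $a_0<a<1$, where $a_0<1$ is an absolute constant.

*Proof.* (i) Let $x=1/\mathrm{Var}(S_1|U_1)$ and $y=1/\mathrm{Var}(S_2|U_2)$. Direct computation gives $e^{-2\psi}=a^2x+y-xy$ and $e^{-2\psi'}=a^2y+x-xy$. Since $\lambda=\psi+\psi'-\ell$,

$$a^2e^{-2\lambda}=a^2(x+y)^2-(1+a^2)xy(x+y)+(1-a^2)^2xy+x^2y^2.$$

For fixed $xy$, the right side is strictly convex in $x+y$. On $[0,1]^2$ it is therefore largest when $x=y$ or $\max(x,y)=1$. In the first case it is at most $(1+a^2)^4/16<a^2$. In the second it equals $a^2(1-(1-a^2)xy)$.

So $\lambda>0$ except at $(0,1)$ and $(1,0)$, where $\min(\psi,\psi')=0$. Now use Lemma 3 when the minimum is small, the identity $\lambda=\psi+\psi'-\ell$ when it is large, and compactness in between.

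(ii) Take $a\ge1/2$. By symmetry we may assume $d_1\ge d_2$, and it suffices to show $d_2\le\psi/2$. Suppose instead that $d_2>\psi/2$. Then $\Gamma\le\psi<\ell$.

Put $\vartheta=(1-a^2)/2$. By (5), $d_i\le\vartheta\mu_i(a^2)$ and $J_1\le\psi/\vartheta$. Lemma 3 gives

$$\psi/2<d_2\le C\psi\big(\vartheta+\sqrt{\psi/\vartheta}\big)$$

with $C$ absolute. For $a$ near $1$ this forces $\psi\ge c_1\vartheta$, with $c_1>0$ absolute. Hence $\mu_i(a^2)\ge c_1/2$ for both users.

Let $X_i'$ be a conditionally independent copy of $X_i$ given $(U_i,aX_i+Z)$, using separate noises for the two users. Put $D_i=|X_i-X_i'|$. Then $\mathbb ED_i^2\ge c_1$ and $\mathbb ED_i^4\le C$. So, with probability bounded below, the independent variables $D_1,D_2$ both lie in a fixed compact subset of $(0,\infty)$.

Adjoin the unordered pair $\{X_i,X_i'\}$ to $U_i$. By exchangeability, $X_i$ is conditionally uniform on that pair. Hence $\Gamma\ge\mathbb Ef(D_1,aD_2)$, where

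$$f(x,y)=I(\xi_1;\xi_2\,|\,x\xi_1+y\xi_2+Z)$$

for independent fair bits $\xi_1,\xi_2$. The function $f$ is continuous. It is positive for $x,y>0$, because the posterior odds ratio of the two bits is $e^{-xy}\ne1$.

Thus $\Gamma\ge c_2$ for an absolute constant $c_2>0$. This contradicts $\Gamma<\ell$ when $a$ is close to $1$. ∎

## 5. The asymptotic regime

From now on $k\ge3$ and

$$P_1=t^{k+1},\qquad P_2=t^k,\qquad\varepsilon=1/t,\qquad m=\frac{1-b^2}{a^2b^2P_2}\asymp\varepsilon^k .$$

Asymptotic notation refers to $t\to\infty$ with all other parameters fixed. Let $T_1=1+P_1+a^2P_2$ and $T_2=1+b^2P_1+P_2$, and put

$$F=\tfrac12\log P_1,\qquad F_1=\tfrac12\log T_1=F+\frac{a^2\varepsilon}2+o(\varepsilon),\qquad F_2=\tfrac12\log\frac{T_2}{b^2}=F+\frac{\varepsilon}{2b^2}+o(\varepsilon).$$

For a mode, let $\Delta_i=D(Y_i\|N(0,T_iI))$ and $\Delta=\Delta_1+\Delta_2$. By (6), every scheme satisfies

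$$\langle B_1\rangle\le F_1+\langle d_2-\Delta_1\rangle,\qquad\langle B_2\rangle\le F_2-\langle\psi+\Delta_2\rangle,\qquad \langle B_4\rangle\le F_2+\langle K+d_2\rangle. \tag{9}$$

The first two are equalities when both users spend their full power.

By Jensen's inequality, modes of total weight $p$ contribute at most $\frac p2\log(T_i/p)$ to $\langle M_i\rangle$. Since $K\le M_1$ and $B_3\le M_1+M_2$, for fixed $c>0$,

$$\text{modes of total weight }O(\varepsilon^c)\text{ contribute }O(\varepsilon^c\log t)\text{ to }\langle K\rangle\text{ and to }\langle B_3\rangle. \tag{10}$$

### Nearly Gaussian outputs limit the efficiency

**Lemma 5.** Uniformly over modes of length $n$ with $\Delta\le\varepsilon^{k-1/2}$,

$$\mathbb E|X_1|^2=nP_1(1+o(\varepsilon)),\qquad\mathbb E|X_2|^2=nP_2(1+o(1)),\qquad K\le(\eta_0+o(1))\frac\psi m+o(\varepsilon).$$

Here $\eta_0=1$ for Gaussian modes. For arbitrary modes and $k$ large in terms of $n$, we may take $\eta_0=1+C_nk^{-3/2}\log k$.

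*Proof.* Put $\xi=X_1/\sqrt{P_1}$, $W=X_2/\sqrt{P_2}$ and $\rho=\varepsilon^{k/2-1/4}\le\varepsilon^{5/4}$. Apply Talagrand's inequality to both outputs. For each $c\in\{a,1/b\}$ we obtain $G_c\sim N(0,(1+c^2\varepsilon)I)$, on a common probability space, with

$$\|\xi+c\sqrt\varepsilon\,W-G_c\|_2=O(\rho). \tag{11}$$

Since $a\ne1/b$, comparing second moments proves the first two claims.

Solving the two relations (11) shows that each of $\xi$ and $\sqrt\varepsilon W$ is within $O(\rho)$ in $L^2$ of a uniformly subgaussian vector. Therefore the truncations

$$\xi'=\xi\,\mathbf 1\{|\xi|\le\log t\},\qquad W'=W\,\mathbf 1\{\sqrt\varepsilon|W|\le\log t\}$$

also satisfy (11), and $\|W-W'\|_2=O(\rho/\sqrt\varepsilon)=O(\varepsilon^{3/4})$.

By Cauchy–Schwarz, the moments of $\xi'+c\sqrt\varepsilon W'$ of order less than $k$ are within $O(\rho\log^kt)$ of those of $G_c$. The same then holds for cumulants, which add over the independent summands $\xi'$ and $c\sqrt\varepsilon W'$.

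Subtract the relations for the two values of $c$. This shows that the cumulants of $W'$ of order $j\le k-1$ are within $O(\rho\,\varepsilon^{-j/2}\log^kt)=o(1)$ of those of $G$. So Lemma 2 applies to $W'$ with $j=k-1$.

Let $V=S_1/(ab\sqrt{P_2})$. By (5), $J(V|U_1)\le2\psi/m$. Adding noise increases entropy, so $K\le\psi_0+I(W;W+V|U_1)$. The HWI inequality and Lemma 2 now give

$$K\le\psi+\eta_0\frac\psi m+C\varepsilon^{3/4}\sqrt{\psi/m}.$$

The last term is at most $C(\varepsilon^{1/4}\psi/m+\varepsilon^{5/4})$, which proves the third claim.

For a Gaussian mode, use instead $I(W;W+V|U_1)\le\frac12\mathrm{Var}(W)J(V|U_1)$. ∎

### Two modes for achievability

Both modes below use powers exactly $P_1,P_2$ and have $U_2=X_2$. Splittings in which one user is entirely common appear in [19, 20]. When $U_2=X_2$,

$$d_2=0,\qquad B_3=I(X_1;S_1)+d_1+K,\qquad B_4=B_2+K,\qquad B_5=B_1+B_3-K .$$

The **plain mode** has Gaussian inputs and constant $U_1$. Direct computation gives

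$$\Delta=0,\qquad\psi\le ma^2\varepsilon/2,\qquad\beta_2\ge K=a^2\varepsilon/2+o(\varepsilon). \tag{12}$$

The **structured mode** is built from a $k$-pair $(W,V)$ of rate $\iota$ and efficiency $\eta$.

We first correct the moments of $V$. The Gaussian moment vector, up to order $k$, is interior to the convex set of moment vectors of finitely supported laws. Otherwise a separating hyperplane would give a nonzero nonnegative polynomial with nonpositive Gaussian mean.

The cumulants of $V/\sqrt\Lambda$ tend to zero as $\Lambda\to\infty$. So for a large fixed $\Lambda$ there is an independent, finitely supported $V'$ such that $V+V'$ has the moments of $N(0,\Lambda I)$ up to order $k$. Set

$$X_2=\sqrt{P_2}\,W,\qquad U_1=\sqrt{P_1-\Lambda a^2P_2}\;G+a\sqrt{P_2}\,V',\qquad X_1=U_1+a\sqrt{P_2}\,V .$$

This mode satisfies

$$\Delta=O(\varepsilon^{k+1}),\qquad\psi\le m\iota/\eta,\qquad\min(K,\beta_2)\ge\iota-o(1). \tag{13}$$

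The bound on $\psi=\psi_0$ follows from de Bruijn's identity. Given $U_1$, the two receivers see rescaled versions of $W+V$ and $W/(ab)+V$, plus Gaussian noise of variance $O(1/P_2)$. By de Bruijn's identity again, this noise costs $O(1/P_2)$ in mutual information. This proves the last bound in (13).

For $\Delta$ we use moment matching, as in [21]. After normalization, each of $Y_1$, $Y_2$, $S_1$ and $X_1+Z_1$ has the form $\rho R+\sqrt{1-\rho^2}\,G$. Here $\rho^2=O(\varepsilon)$, and $R$ is a fixed subgaussian vector with standard Gaussian moments up to order $k$. In terms of the orthonormal Hermite polynomials $\mathsf H_{\mathbf j}$, the $\chi^2$-divergence of this vector from $G$ is

$$\sum_{|\mathbf j|>k}\rho^{2|\mathbf j|}\big(\mathbb E\,\mathsf H_{\mathbf j}(R)\big)^2 .$$

By Mehler's formula and subgaussianity, the series converges for some fixed $\rho>0$. It is therefore $O(\varepsilon^{k+1})$, and so is the relative entropy.

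It follows that in both the plain and the structured mode,

$$B_1=F_1+o(\varepsilon),\qquad B_2=F_2+o(\varepsilon),\qquad\beta_1=F+o(\varepsilon),\qquad B_3=F+K+o(\varepsilon). \tag{14}$$

Modes of different lengths can be time shared after taking independent repetitions.

## 6. Proof of Theorem 1

Let $a=b$, keep $\ell$ and $\lambda$ from Lemma 4, and put

$$g=\frac{a^{-2}-a^2}4,\qquad A=\frac{a^2}2+g+\frac g{2\ell},\qquad S^*=\frac{F_1+F_2}2=F+\Big(\frac{a^2}2+g\Big)\varepsilon+o(\varepsilon).$$

### Upper bound

Consider Gaussian schemes in case (i), and arbitrary schemes of length one in case (ii). We show that the sum rate $S$ satisfies

$$S\le S^*-\frac{m\varepsilon}2\Big(\frac A{\eta_0}-o(1)\Big). \tag{15}$$

We may assume $S\ge S^*-Am\varepsilon$. By (9),

$$2S\le2S^*-\langle\Delta+\lambda\rangle. \tag{16}$$

Lemma 4 gives $\lambda\ge0$. So the modes with $\Delta+\lambda>\varepsilon^{k-1/2}$ have total weight $O(\varepsilon^{3/2})$. By (10), they contribute $o(\varepsilon)$ to $\langle B_3\rangle$.

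Call a remaining mode *type 1* if $\psi\le\psi'$, and *type 2* otherwise. Let $\tau$ be the total weight of type 2.

*Type 1.* Lemmas 4 and 3 give $d_2\le o(\varepsilon)$ and $\psi\le(1+o(1))\lambda$. The first bound in (7) and Lemma 5 yield

$$B_3\le F+(\eta_0+o(1))\lambda/m+o(\varepsilon).$$

*Type 2.* In the same way, $d_1\le o(\varepsilon)$ and $\psi'\le(1+o(1))\lambda$. Hence $B_2\le F-\ell+o(1)$. Stam's inequality, Jensen's inequality and the symmetric form of (5) give

$$I(U_2;S_2)\le\tfrac12\log\big(\mathrm{Var}(S_2)\,J_2\big)\le\ell+\tfrac12\log(2\lambda/m)+o(1).$$

The second bound in (7) and $\log x\le x-1$ now yield

$$B_3\le F+\lambda/m-\tfrac12+o(1).$$

*Averaging.* Since $\eta_0\ge1$,

$$S\le\langle B_3\rangle\le F+(\eta_0+o(1))\frac{\langle\lambda\rangle}m-\Big(\frac12-o(1)\Big)\tau+o(\varepsilon).$$

Every mode has $d_2\le\ell$, so (9) also gives $S\le F_1+\tau\ell+o(\varepsilon)$. Hence $\tau\ge(g/\ell-o(1))\varepsilon$.

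Together these bounds imply $\langle\lambda\rangle\ge m\varepsilon(A/\eta_0-o(1))$. With (16), this proves (15).

### Lower bound

We add a **reverse mode**. Its inputs are Gaussian at full power, with $U_1=X_1$ and $\mathrm{Var}(X_2|U_2)=a^2P_2$. Direct computation gives

$$\Delta=0,\quad\lambda\le m/2,\quad B_1-B_2=2\ell+o(1),\quad\min(B_3,\beta_1+\beta_2)\ge F-o(1).$$

Fix a $k$-pair and a constant $\sigma>g/\iota$. Give weight $\sigma\varepsilon$ to the structured mode, weight $\tau$ to the reverse mode, and the rest to the plain mode. By (14), we can choose $\tau=(g/\ell+o(1))\varepsilon$ so that $\langle B_1\rangle=\langle B_2\rangle$ exactly. Call this common value $S$.

Equality holds in (16), and $\langle\Delta\rangle=O(\varepsilon^{k+2})=o(m\varepsilon)$. By (12) and (13),

$$S\ge S^*-\frac{m\varepsilon}2\Big(\frac{a^2}2+\frac{\sigma\iota}\eta+\frac g{2\ell}+o(1)\Big).$$

Both $\langle B_3\rangle$ and $\langle\beta_1+\beta_2\rangle$ are at least $F+(a^2/2+\sigma\iota-o(1))\varepsilon$. For large $t$ this exceeds $S^*\ge S$.

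It remains to split $S$ between the users. The other constraints in (1) read

$$R_1\le\min(\langle\beta_1\rangle,\langle B_5\rangle-S),\qquad R_2\le\min(\langle\beta_2\rangle,\langle B_4\rangle-S).$$

These two caps are nonnegative, since $B_5\ge B_1$ and $B_4\ge B_2$. Their sum is at least $S$, because

$$B_4+B_5=B_1+B_2+B_3,\qquad\min(\beta_1+B_4,\beta_2+B_5)\ge B_1+B_2 .$$

The last inequality follows from $I(U_j;Y_i|U_i)\ge I(U_j;Y_i)$. So $S$ is achievable.

Letting $\sigma\downarrow g/\iota$, we obtain the achievable sum rate

$$S^*-\frac{m\varepsilon}2\Big(A-g\Big(1-\frac1\eta\Big)+o(1)\Big). \tag{17}$$

### Comparison

For (i), take $k=3$ and $\eta_0=1$, and use Lemma 1(i). The scheme has length one, and $\eta$ can be arbitrarily large. Since $m\varepsilon=(1-a^2)/(a^4P_1)$, subtracting (15) from (17) gives the stated bound.

For (ii), use Lemma 1(ii). Then

$$g(1-1/\eta)\ge \frac g{10k+1},\qquad A(1-1/\eta_0)=O(k^{-3/2}\log k).$$

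Fix $k$ so large that the first quantity exceeds the second. Then (17) exceeds (15) for all large $t$. ∎

## 7. Proof of Theorem 2

Let $\mathcal M$ be the class of Gaussian modes in case (i), and the class of all modes of length $n$ in case (ii). By Lemma 1, we can choose $k$ and a $k$-pair whose efficiency $\eta$ exceeds the constant $\eta_0$ of Lemma 5. In case (i), take $k=3$ and dimension one. Put $r=\iota/2$.

Define

$$\kappa=\sup_{\mathcal M}\frac{d_2}\psi .$$

No power constraint is imposed in this supremum, so $\kappa$ does not depend on $t$. It is positive, as one sees by taking $U_1=X_1$, $U_2$ constant and $X_2$ Gaussian. It is finite, because

$$d_2\le\min\big(C'\psi^{3/2},\log(1/a)\big). \tag{18}$$

In this section put

$$\lambda=\kappa\psi-d_2,\qquad S^*=\frac{F_1+\kappa F_2}{1+\kappa}.$$

Then $\lambda\ge0$ on $\mathcal M$. By (9), any sum rate $S$ allowed by (1) satisfies

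$$(1+\kappa)S\le(1+\kappa)S^*-\langle\Delta_1+\kappa\Delta_2+\lambda\rangle. \tag{19}$$

### Upper bound

We claim that for schemes built from $\mathcal M$,

$$R_2\ge r-\varepsilon\quad\Longrightarrow\quad S\le S^*-\frac{\kappa m}{1+\kappa}\Big(\frac r{\eta_0}-o(1)\Big). \tag{20}$$

We may assume $S\ge S^*-mr$. Then (19) gives $\langle\Delta\rangle=O(\varepsilon^k)$, and (9) gives $\langle\psi\rangle\le F_2-S=O(\varepsilon)$. So the modes with $\Delta>\varepsilon^{k-1/2}$ or $\psi>\sqrt\varepsilon$ have total weight $O(\sqrt\varepsilon)$.

On all other modes, (18) gives $\lambda\ge(\kappa-o(1))\psi$. By Lemma 5 and (10),

$$\langle K\rangle\le(\eta_0+o(1))\frac{\langle\lambda\rangle}{\kappa m}+o(1).$$

On the other hand, (9) and $d_2\le\kappa\psi$ give

$$R_2\le\langle B_4\rangle-S\le\langle K\rangle+O(\varepsilon).$$

Thus $\langle\lambda\rangle\ge\kappa m(r/\eta_0-o(1))$, and (19) proves (20).

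### A balancing mode

By (18), modes with $d_2/\psi\ge\kappa/2$ have $\psi$ in a fixed compact subset of $(0,\infty)$. For each $t$ we can therefore choose a mode in $\mathcal M$ with $\lambda\le m$ and $d_2\ge c$, where $c>0$ does not depend on $t$.

We now make its inputs exactly Gaussian. Take independent $\tilde X_i\sim N(0,P_iI)$, and use the inputs $\tilde X_i$ with the auxiliaries

$$\tilde U_i=(U_i,\;X_i-\tilde X_i).$$

Given $\tilde U_i$, the new input is a translate of the old one. So the effect on $d_1$ and $d_2$ is that of enlarging each $U_i$ by a noisy observation of $X_i$.

This enlargement replaces $\mu_i(s)$ by $\mu_i(s+1/P_i)$, and it does not increase $\Gamma$ or its counterpart at receiver 2. By (5), each $d_i$ decreases by at most $O(1/P_i)$. The new mode lies in $\mathcal M$ and, for large $t$, satisfies

$$\Delta=0,\qquad\lambda=O(m),\qquad B_1-B_2=F_1-F_2+d_2+\psi\ge c/2 .$$

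### Lower bound

Fix $\sigma\in(1/2,1)$ with $\sigma\iota/\eta<r/\eta_0$. This is possible because $\eta>\eta_0$.

Give weight $\sigma$ to the structured mode, weight $\tau$ to the balancing mode, and the rest to the plain mode. By (14), some $\tau=O(\varepsilon)$ makes $\langle B_1\rangle=\langle B_2\rangle$. Call this value $S$. Equality holds in (19), so (12) and (13) give

$$S\ge S^*-\frac{\kappa m}{1+\kappa}\Big(\frac{\sigma\iota}\eta+o(1)\Big). \tag{21}$$

Moreover $S=F+o(1)$. Since $\tau F=o(1)$, equations (12)–(14) give

$$\langle\beta_1\rangle\ge F-o(1),\qquad\langle\beta_2\rangle\ge\sigma\iota-o(1),$$

$$\min(\langle B_3\rangle,\langle B_4\rangle)\ge F+\sigma\iota-o(1),\qquad\langle B_5\rangle\ge2F-o(1).$$

Because $0<r<\sigma\iota$, the pair $(S-r,r)$ satisfies all of (1) for large $t$. It therefore lies in $\mathcal C$, and in case (i) it lies in $\mathrm{HK}_1$.

By (20) and (21), this pair is outside the closure of the rates obtainable from $\mathcal M$. That closure is $\mathcal G$ in case (i) and $\mathrm{HK}_n$ in case (ii). ∎
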